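\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tE}{\widetilde E}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mob}{Mob}

\title{Huber's theorem for locally conformally flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete locally conformally flat manifold of dimension $n\ge3$, with Ricci curvature in $L^{n/2}$ and finitely generated fundamental group, is conformal to a complete manifold that is flat outside a compact set. In particular it has finite topological type. Nothing is assumed about the developing map, the volume of balls or the sign of the curvature. In every odd dimension we show by an example that finite generation cannot be omitted.
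\end{abstract}
\maketitle

\section{Introduction}

Huber \cite{H} proved that a complete surface of finite total curvature is conformal to a closed surface with finitely many punctures. Equivalently, its conformal class contains a complete metric that is flat outside a compact set.

In dimension $n\ge3$ it is natural to ask the same question for complete locally conformally flat manifolds satisfying the scale invariant condition
\begin{equation}\label{energy}
\En:=\int_M|Ric_g|^{\frac n2}\,dV_g<\infty .
\end{equation}
Hyperbolic manifolds of finite volume show that the ends need not be punctures. Their cusps are nevertheless conformal to complete flat ends, so they do not contradict the second form of Huber's theorem.

Earlier results rely on further hypotheses, which either prevent collapse or place the manifold inside a compact one. Chang, Qing and Yang \cite{CQY} treated dimension four under a positive lower bound on the scalar curvature, other pointwise curvature bounds, and finite total $Q$-curvature. Carron and Herzlich \cite{CH} studied \eqref{energy}. They obtained a compactification in dimension four from a Sobolev inequality and a decay condition on the scalar curvature, with partial results in other dimensions. For domains in closed manifolds, the results of \cite{CH,Ca} were brought to a sharp form in \cite{CL}.

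\begin{thm}[Chen--Li]
If a domain in a closed Riemannian manifold of dimension $n\ge3$ has a complete conformal metric satisfying \eqref{energy}, then its complement is finite.
\end{thm}

The metric near the resulting punctures is studied in \cite{LW,T}. Ma and Qing \cite{MQ} were able to start from an immersion instead of an embedding.

\begin{thm}[Ma--Qing]
Let $(M^n,g)$, $n\ge5$, be complete and conformally immersed in $\Sp^n$. Suppose that $Ric_g\ge0$ outside a compact set, or that $Ric_g^-\in L^1\cap L^\infty$ and $R_g,\nabla R_g$ are bounded. Then the immersion is an embedding with finite complement.
\end{thm}

See \cite{De} for recent applications to simply connected manifolds with $R_g\geq 0$.

Our purpose is to answer the question with no analytic hypothesis other than \eqref{energy}. We call an end a \emph{puncture} if it has a neighborhood conformal to $\{\xi\in\R^n:|\xi|\ge1\}/G$, where $G\subset O(n)$ is finite and acts freely.

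\begin{thm}\label{main}
Let $(M^n,g)$, $n\ge3$, be a complete locally conformally flat manifold satisfying \eqref{energy}. If $\pi_1(M)$ is finitely generated, then $g$ is conformal to a complete metric that is flat outside a compact set.

In particular, $M$ is the interior of a compact manifold with boundary. Each end is either a puncture or has a parabolic element in its holonomy.
\end{thm}

Conversely, a complete manifold that is flat outside a compact set satisfies \eqref{energy} and has finite topological type \cite{Ab}. So Theorem \ref{main} characterizes the conformal classes in question. For the structure of complete flat ends see \cite{ES}. The finite point compactification theorem now takes the following form.

\begin{cor}\label{points}
Under the hypotheses of Theorem \ref{main}, $M$ is conformal to a closed manifold minus a finite set if and only if its ends are simply connected. Every complete, simply connected, locally conformally flat manifold satisfying \eqref{energy} is conformal to $\Sp^n$ minus a finite set.
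\end{cor}

One cannot replace $Ric_g$ by $Ric_g^-$ in Theorem \ref{main}, by the examples in \cite{Ca} and \cite[\S3.1]{MQ}. In contrast with the case of surfaces, the hypothesis on $\pi_1$ is also needed.

\begin{thm}\label{example}
For every odd $n\ge3$ there is a complete locally conformally flat $n$-manifold with bounded curvature and finite volume whose space of ends is a Cantor set.
\end{thm}

We do not construct such examples in even dimensions.

The analytic starting point of the proof of Theorem \ref{main} is an observation of Chen and Li \cite[Theorem 3.4]{CL}: if there is little curvature along a cone ending at a missing point, then the metric there resembles a Euclidean metric inverted at that point. We apply this on the universal cover, measuring scales with the Kulkarni--Pinkall metric, and add to it a backward uniqueness statement. This shows that away from punctures the Kulkarni--Pinkall metric collapses at infinity. It also bounds the volume of a suitable part of $M$ by $\En$.

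The main difficulty is that the holonomy need not be discrete, so the collapsed region need not consist of Margulis tubes and cusps. It may collapse along small rotations, and the axis may change from place to place. We show that when $\pi_1(M)$ is finitely generated this can happen only through axes of codimension two. The volume bound prevents two such axes from meeting along a hyperbolic plane. A separation argument in the universal cover then excludes them altogether. What remains of each end has a similarity structure, and we prove that this structure is Euclidean and complete.

Several tools are borrowed from elsewhere. The local Margulis lemma for non-discrete holonomy is modeled on \cite{BLP}, and we use the mass transport principle in the form familiar from \cite{BS}. The continuation of an inverse of the developing map around an isolated singularity recalls \cite{Z}. The use of incomplete rays in similarity manifolds goes back to \cite{F}. The examples combine the collapse of graph manifolds \cite{CG} with conformal gluing of Seifert pieces, for which compare \cite{K}.

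Section \ref{s2} collects preliminaries. Section \ref{s3} contains the estimates that use \eqref{energy}, and Section \ref{s4} rules out collapse along rotations. The theorems are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notations}
Manifolds are connected. Except in the proof of Theorem \ref{example}, $(M,g)$ is complete, locally conformally flat and satisfies \eqref{energy}. Constants $C,c>0$ depend only on $n$ unless we say otherwise.

Let $\Gamma=\pi_1(M)$, let $D:\tM\to\Sp^n$ be the developing map, and let $\rho:\Gamma\to\Mob(n)$ be the holonomy. We regard $\Sp^n=\R^n\cup\{\infty\}$ as the boundary of $\Hy=\Hy^{n+1}=\{(\xi,h):h>0\}$, on which $\Gamma$ acts through $\rho$. The visual metric from $z=(a,h)$ has length element
\[v_z(\xi)=\frac{2h}{h^2+|\xi-a|^2}\,|d\xi| .\]
A sequence in $\tM$ \emph{diverges in $M$} if its projection leaves every compact set.

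If $\tM$ is conformal to $\Sp^n$, then $M$ is closed. If $\tM$ is conformal to $\R^n$, then $\Gamma$ acts freely by similarities, hence by isometries. Theorem \ref{main} is clear in these cases, and we exclude them from now on.

\subsection{$\epsilon$-regularity}
The following is \cite[Corollary 2.3, Lemma 2.4, Proposition 2.6]{CL}, combined with the Sobolev embedding theorem.

\begin{lem}\label{reg}
Let $g_i=e^{2w_i}|d\xi|^2$ be metrics on a connected open set $\Omega\subset\R^n$. Suppose that $\int_{\Omega'}|Ric_{g_i}|^{n/2}dV_{g_i}\to0$ for every $\Omega'\Subset\Omega$. After adding constants to $w_i$ and passing to a subsequence, $w_i\to w_P$ and $e^{w_i}\to e^{w_P}$ in $L^1_{loc}(\Omega)$ for some $P\in\Sp^n\setminus\Omega$. Here $w_P=-2\log|\xi-P|$ and $w_\infty=0$.
\end{lem}

We call $P$ the \emph{pole} of the limit.

\subsection{The Kulkarni--Pinkall metric}
A \emph{round ball} of $\tM$ is an open set $B$ that $D$ maps bijectively onto a round ball of $\Sp^n$. The map $D$ is injective on the union of two intersecting round balls. A point $p\in\partial D(B)$ is an \emph{ideal point} of $B$ if $(D|_B)^{-1}(\xi)$ leaves every compact set as $\xi\to p$. If $p$ is not ideal, this inverse extends across $p$. Since $\Gamma$ acts freely,
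\begin{equation}\label{free}
\text{if $\ga\ne1$ and $\ga B\cap B\ne\emptyset$, then $\rho(\ga)$ has no fixed point in $D(B)$.}
\end{equation}

We use the following results of \cite{KP}. Among the round balls containing $x$, there is a unique one, $B_x$, whose hyperbolic metric at $x$ is smallest. These smallest values define a complete $\Gamma$-invariant conformal metric $\kappa$ of class $C^{1,1}$. The point $x$ lies in the hyperbolic convex hull of the ideal points of $B_x$, and $B_y=B_x$ for all $y$ in this hull.

\emph{Distances $d$, metric balls $B(x,R)$ and volumes in $\tM$ and $M$ always refer to $\kappa$.}

Let $\Phi(x)\in\Hy$ be the orthogonal projection of $D(x)$ to the hyperplane spanning $\partial D(B_x)$. Then $\Phi$ is equivariant, and the length element of $\kappa$ at $x$ is $v_{\Phi(x)}(Dx)$. For nearby $x,y$, the points $\Phi(x),\Phi(y)$ are the images of $Dx,Dy$ under the nearest point retraction onto the convex hull of $\Sp^n\setminus D(B_x\cup B_y)$. Hence $\Phi$ is $1$-Lipschitz.

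It follows that $\kappa$ is uniformly bi-Lipschitz to the hyperbolic metric of $B_x$ on the hyperbolic unit ball about $x$. So volumes and covering numbers of balls of given radius in $\tM$ are uniformly controlled. Put
\[m(x)=\#\{\sigma\in\Gamma:d(x,\sigma x)\le1\}.\]
A covering argument gives
\begin{equation}\label{mult}
\#\{\sigma\in\Gamma:d(x,\sigma y)\le R\}\le C(R)\,m(y).
\end{equation}
If $k\ge0$ is a Borel function on $\tM\times\tM$ invariant under the diagonal action of $\Gamma$, Fubini's theorem gives the mass transport identity
\begin{equation}\label{mtp}
\int_M\int_{\tM}k(x,y)\,dy\,dx=\int_M\int_{\tM}k(x,y)\,dx\,dy .
\end{equation}

Call $x$ \emph{$R$-good} if $\int_{B(x,R)}|Ric_g|^{n/2}dV_g<1/R$, and \emph{$R$-bad} otherwise. By \eqref{mtp} and \eqref{mult} respectively,
\begin{gather}
\vol(\{R\text{-bad points}\}/\Gamma)\le C(R)\,\En,\label{badvol}\\
\text{if $x_i$ diverges in $M$ and $m(x_i)$ is bounded, then $x_i$ is eventually $R$-good.}\label{badcpt}
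\end{gather}

\subsection{Frames}
Let $\R^n_+=\{\xi_n>0\}$ and $o=(0,\dots,0,1)$. A \emph{frame} is a conformal diffeomorphism $\phi$ of $\R^n_+$ onto a round ball of $\tM$. We write $\hat\phi=D\circ\phi\in\Mob(n)$ and
\[\phi_t(\xi)=\phi(e^{-t}\xi).\]
The \emph{base point} of $\phi$ is $\phi(o)$, and its \emph{tip} is $\hat\phi(0)$. The frame is \emph{pointed} if its tip is an ideal point of its image. It is \emph{$L$-full} if $\phi^*\kappa\ge L^{-2}|d\xi|^2$ at $o$. Note that always $\phi^*\kappa\le\xi_n^{-2}|d\xi|^2$.

Two frames $\phi,\psi$ are \emph{$\beta$-close} if their images meet and $\hat\phi,\hat\psi$ are within distance $\beta$ in a fixed left invariant Riemannian metric on $\Mob(n)$. For small $\beta$ their base points are then within distance $C\beta$.

\begin{lem}\label{frames}
Let $\phi$ be $L$-full with base point $x$.
\begin{itemize}
\item[(1)] The point $\hat\phi^{-1}\Phi(x)$ lies in a compact subset of $\Hy$ depending only on $L$. Hence the $L$-full frames based in a compact set form a compact family, and those based in a unit ball fall into $C(L,\beta)$ classes of mutually $\beta$-close frames.
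\item[(2)] If $\phi$ is pointed, then $\phi_t$ is $C(L)$-full for all $t\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
Assume $\hat\phi=\mathrm{id}$. The density of $v_{\Phi(x)}$ is at least $1/L$ at $o$. It is at most $C$ near $o$, since $\Phi$ is Lipschitz. The formula for $v_z$ now gives (1).

For (2), let $y=\phi_t(o)$. The ball $D(B_y)$ omits the ideal point $0$. Either it omits $o$ as well, or its hyperbolic density at $o$ is at least $1/L$. In both cases it omits a point $q$ with $|q|\ge c(L)$. Its density at $\xi=e^{-t}o$ is therefore at least $|q|/(|\xi||\xi-q|)\ge c'(L)e^t$.
\end{proof}

\subsection{Small deck transformations}
We view $X\in\mathfrak{so}(n+1,1)$ as a vector field on $\Hy\cup\Sp^n$. For $z\in\Hy$, let $|X|_z$ be its Hilbert--Schmidt norm in a Lorentz basis with timelike vector $z$. Along any geodesic $|X|^2=ae^{2t}+b+a'e^{-2t}$ with $a,b,a'\ge0$. Thus $\log|X|_z$ is convex and $1$-Lipschitz. For $x\in\tM$ we abbreviate $|X|_{\Phi(x)}$ to $|X|_x$.

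Fix a small $\mu>0$. For $\ep\le\mu$, an element $\ga\in\Gamma\setminus\{1\}$ is \emph{$\ep$-small at $x$} if
\[\ga x\in B_x,\qquad \rho(\ga)=\exp X_\ga,\qquad |X_\ga|_x\le\ep .\]
\emph{Small} means $\mu$-small. Here $X_\ga$ is the principal logarithm of $\rho(\ga)$, and it is nonzero by \eqref{free}. Only finitely many elements are small at points of a given compact set. Let $\lambda(x)$ be the least value of $|X_\ga|_x$ over the elements small at $x$, and $\lambda(x)=\infty$ if there are none.

\begin{lem}\label{small}
If $\mu\le\mu(n)$, the following hold.
\begin{itemize}
\item[(1)] If $\ga$ is small at $x$ and $|X_\ga|\le\mu$ along a path from $x$, then $\ga$ is small along the path.
\item[(2)] If $m(x_i)\to\infty$, then $\lambda(x_i)\to0$.
\item[(3)] Elements small at the same point commute, and so do their fields.
\end{itemize}
\end{lem}

\begin{proof}
(1) For $y$ on the path, $\rho(\ga)Dy$ has a lift in $B_y$, close to $y$. This lift and $\ga y$ depend continuously on $y$ and agree at $x$, so they agree throughout.

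(2) Let $\phi$ be a frame onto $B_{x_i}$ based at $x_i$. By Lemma \ref{frames}(1), two of the frames $\sigma\phi$ with $d(x_i,\sigma x_i)\le1$ are $o(1)$-close. The quotient of the two corresponding elements is $o(1)$-small at $x_i$.

(3) This is the Zassenhaus argument. Suppose it fails at $x$, and let $\beta$ have least norm among the small elements that fail to commute with some small $\alpha$. The commutator $\zeta=[\alpha,\beta]$ is small with $|X_\zeta|_x\le C\mu|X_\beta|_x<|X_\beta|_x$, so it commutes with $\alpha$ and $\beta$. Taking logarithms, $X_\alpha,X_\beta,X_\zeta$ span a Heisenberg algebra. A nilpotent subalgebra fixes a point of $\Hy\cup\Sp^n$, and $\mathfrak{so}(n+1)$ has no Heisenberg subalgebra. So we may assume that these are similarity fields $A\xi+v$. Their linear parts are normal matrices and commute. Then $X_\zeta$ is a constant vector lying both in $\operatorname{im}A_\alpha+\operatorname{im}A_\beta$ and in its orthogonal complement $\ker A_\alpha\cap\ker A_\beta$. Hence $X_\zeta=0$, a contradiction.
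\end{proof}

A nonempty commuting family of nonzero fields has a \emph{center} in three cases.
\begin{itemize}
\item If it contains a parabolic field, the center is the fixed point of that field.
\item If it contains a loxodromic field, the center is the axis of that field.
\item If all its members are elliptic and their common fixed set in $\Hy$ is a point or a geodesic, the center is that set.
\end{itemize}
Otherwise all members are elliptic and fix a common hyperbolic plane pointwise. A larger commuting family preserves the center, and so has the same center. Every elliptic member fixes the center pointwise. A commuting family of elliptic fields lies in a maximal abelian subalgebra of $\mathfrak{so}(n+1)$, so its members have at most $2^n$ different fixed sets.

For $\ep\le\mu/10$, call $x$ \emph{$\ep$-elementary} if the $\ep$-small elements at $x$ have a center $\cc(x)$. By Lemma \ref{small}, $\cc$ is equivariant and locally constant on the set of $\ep$-elementary points.

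In the next lemma $F$ is a complete totally geodesic subspace of $\Hy$ or a point of $\Sp^n$. In the first case $b_F$ is the distance from $F$. In the second case $b_F$ is a Busemann function of $F$, and the perpendicular from a point to $F$ means the ray to $F$.

\begin{lem}\label{mono}
\begin{itemize}
\item[(1)] If $X$ preserves $F$ and $z$ is within distance $r$ of the perpendicular from $z'$ to $F$, then $|X|_z\le e^r|X|_{z'}$.
\item[(2)] Let $x\in\tM$, with $d(\Phi(x),F)\ge1$ if $F\subset\Hy$. There is a unit speed path $c:[0,\infty)\to\tM$ from $x$ along which $b_F\circ\Phi$ is nondecreasing and grows by at least $t-C$ in time $t$. If $\ep\le\mu/C$, $\ga$ is $\ep$-small at $c(t)$, and $X_\ga$ preserves $F$, then $\ga$ is $C\ep$-small at $x$.
\end{itemize}
\end{lem}

\begin{proof}
(1) If $F\subset\Hy$, then $|X|$ is even and convex along geodesics orthogonal to $F$. If $F\in\Sp^n$, it is bounded and convex along rays to $F$. In both cases it does not increase along the perpendicular toward $F$.

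(2) Since $x$ lies in the convex hull of the ideal points of $B_x$, one of them is seen from $\Phi(x)$ at an angle at most $\pi/2$ from $\nabla b_F$. Let $c$ be the hyperbolic ray of $B_x$ toward it. This ray lies in the hull, so $\Phi\circ c$ is a geodesic ray. Hyperbolic trigonometry gives the growth of $b_F$, and shows that $\Phi c([0,t])$ is within distance $C$ of the perpendicular from $\Phi c(t)$ to $F$. Now apply (1) and Lemma \ref{small}(1).
\end{proof}

We end with two consequences of \eqref{free}. Suppose first that some element small at $x$ fixes $\infty$. Then $D(B_x)\subset\R^n$. Let $\de(x)$ be the largest radius of a Euclidean ball centered at $Dx$ that lifts to $\tM$ around $x$. Comparing hyperbolic densities gives $\de(x)/2\le\dist(Dx,\partial D(B_x))\le\de(x)$. Therefore
\begin{equation}\label{euc}
d\big(\Phi(x),(Dx,\de(x))\big)\le C,\qquad \kappa\asymp\de^{-2}|d\xi|^2,\qquad
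|X|_x\asymp\frac{|X(Dx)|}{\de(x)}+|\nabla X|
\end{equation}
for every similarity field $X$. By continuity, Lemma \ref{small}(1) can be applied to an element fixing $\infty$ whenever the last expression stays below $c\mu$.

Next, for $F\subset\Hy$ of dimension $k\ge1$, the domain $\Sp^n\setminus\partial F$ is conformal to $F\times\Sp^{n-k}$. Let $h_F$ be the product metric and $\pi_F$ the projection to $F$. For $w\in F$ we have $v_w^2=h_F/\cosh^2d(w,\pi_F(\cdot))$. If $F$ is the fixed set of an element small at $x$, then $D(B_x)$ misses $\partial F$. If also $d(\Phi(x),F)\le1$, we get at $x$
\begin{equation}\label{prod}
D^*h_F\le\kappa\le e^2D^*h_F,\qquad d(\Phi(x),\pi_FDx)\le C .
\end{equation}

\section{Descending to the curvature}\label{s3}

In this section $\Gamma$ is arbitrary. Let $Q=\{|\xi-o|<1/2\}$. For a frame with $\phi^*g=e^{2w}|d\xi|^2$, put
\[\omega(\phi)=\inf_{a\in\R}\int_Q|w-a|,\qquad f(\phi)=\log\int_Qe^w .\]
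Both functions are continuous and $\Gamma$-invariant. The first measures how far $g$ is from being Euclidean in the frame, and the second measures the size of the frame. We begin with the backward uniqueness statement.

\begin{lem}\label{shadow}
There are $\beta_0>0$ and $C_0\geq1$ with the following property. Let $\beta\le\beta_0$, let $\phi,\psi$ be $\beta$-close, and suppose that $\omega(\phi_{-k}),\omega(\psi_{-k})\le\beta$ for $k=0,\dots,l$. Then $\phi_{-k}$ and $\psi_{-k}$ are $C_0\beta$-close for these $k$.
\end{lem}

\begin{proof}
Write $\hat\phi^{-1}\hat\psi=T_v\,S\,T^*_u$, where $T_v$ is a translation, $S$ is a linear similarity, and $T^*_u$ is $T_u$ conjugated by the unit inversion. Then $|v|,|u|,|S-I|\le C\beta$. The transition map between $\phi_{-k}$ and $\psi_{-k}$ is $A_k=T_{e^{-k}v}\,S\,T^*_{e^ku}$. As long as $A_k$ is near the identity, the conformal factors of these two frames satisfy
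\[w^\psi=w^\phi\circ A_k+\log|A_k'|\quad\text{on }\{|\xi-o|<1/4\}.\]
The $L^1$ distance of $\log|A'_k|$ from the constants is at least $ce^k|u|$, so $e^k|u|\le C\beta$. Then $A_{k+1}$ is also near the identity, and we continue by induction.
\end{proof}

We fix $\eta=\eta(n)$ small enough for the next lemma. We also require that $\beta_1=C_0(C_0+1)\eta\le\beta_0$, and that $\beta_1$-close frames have base points within distance $1$.

\begin{lem}\label{descent}
There is $R=R(n)$ such that the following hold.
\begin{itemize}
\item[(1)] If $\phi(o)$ is $R$-good and $\omega(\phi)\le\eta$, then $\omega(\phi_1)\le\eta$ and $|f(\phi_t)-f(\phi)+t|\le\frac12$ for $0\le t\le1$.
\item[(2)] If $\phi$ is pointed and $L$-full with $\omega(\phi)\le\eta$, there is a least integer $l\ge0$ for which $\phi_l(o)$ is $R$-bad. For $0\le k\le l$ we have $\omega(\phi_k)\le\eta$ and $m(\phi_k(o))\le C(L)\,m(\phi(o))$.
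\item[(3)] For each $L$ there are an integer $T_0$ and a number $R_0$ as follows. Let $\phi,\psi$ be pointed $L$-full frames based at an $R_0$-good point $x$, with tips at $v_{\Phi(x)}$-distance at least $1/L$. Then $\omega(\phi_{T_0})\le\eta$ or $\omega(\psi_{T_0})\le\eta$.
\end{itemize}
\end{lem}

\begin{proof}
For the conformal factor $w_P$ with $P\notin\R^n_+$, the value of $\omega$ is positive when $P\ne\infty$, and is $(c+o(1))/|P|$ as $P\to\infty$. Passing from $\phi$ to $\phi_t$ replaces $P$ by $e^tP$. So for small $\eta$ the conclusions of (1) hold strictly for these factors, and (1) follows from Lemma \ref{reg} by contradiction.

For (3), apply Lemmas \ref{frames}(1) and \ref{reg} on the union of the two balls. The pole of a limit is at visual distance at least $1/2L$ from one of the tips. In the corresponding frame $|P|\ge c(L)$, so $\omega<\eta$ after a time $T_0(L)$.

For (2), suppose that all $\phi_k(o)$ are $R$-good. By (1), $\int_0^\infty e^{f(\phi_t)}dt<\infty$. Then the curve $t\mapsto\phi(e^{-t}\xi)$ has finite $g$-length for almost every $\xi\in Q$. These curves leave every compact set, which contradicts completeness. So $l$ exists, and (1) bounds $\omega(\phi_k)$.

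Finally, let $x=\phi(o)$ and $y=\phi_k(o)$. By Lemma \ref{frames}, the frames $\sigma\phi_k$ with $d(y,\sigma y)\le1$ fall into $C(L)$ classes of $\eta$-close frames. Within a class $d(\sigma x,\sigma'x)\le1$, by Lemma \ref{shadow}. Hence each class has at most $m(x)$ members.
\end{proof}

Our first application is a volume bound. Call $x$ \emph{$(L,s,N)$-branching} if it is the base point of $2N$ pointed $L$-full frames such that, in the metric $v_{\Phi(x)}$, the tips are $s$-separated and the first $N$ tips are at distance at least $1/L$ from the last $N$.

\begin{prop}\label{volume}
There is $C_1(L)$ with the following property. Let $0<s<1/2$ and $N\ge C_1\log(1/s)$. Let $Z$ be a finite union of $\Gamma$-orbits of $(L,s,N)$-branching points, and let $S=\bigcup_{z\in Z}B(z,1)$. Then
\[\vol(S/\Gamma)\le C(L,s)\,\En .\]
\end{prop}

\begin{proof}
Choose an integer $T$ with $T_0<T\le\log(1/s)+C(L)$ so large that the following holds. If $\phi,\psi$ are distinct frames among those given at one branching point, and $k,l\ge T$, then $\phi_k$ and $\psi_l$ are not $\eta$-close. This is possible because closeness would put their tips within visual distance $C(L)e^{-k}$.

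By \eqref{badvol}, we may discard the points of $Z$ that are not $\max(R_0,R+T)$-good. At each remaining point, Lemma \ref{descent}(3) shows that all $N$ frames of one of the two groups satisfy $\omega(\phi_{T_0})\le\eta$. Select such a group equivariantly. Stop each selected frame at the first integer $k\ge T$ for which $\phi_k(o)$ is $R$-bad or lies within distance $T_0+1$ of $Z$. By Lemma \ref{descent}(2) this time is finite, and $\omega(\phi_j)\le\eta$ for $T_0\le j\le k$.

Choose an equivariant Borel map $z:S\to Z$ with $d(y,z(y))<1$. For each selected frame at $z(y)$, let $y$ send mass with density $1$ to the unit ball about the stopping point. Each $y\in S$ sends a total mass of at least $cN$.

We now bound the density received at a point $y'$. The stopped frames based in $B(y',1)$ fall into $C(L)$ classes of $\eta$-close frames. By the choice of $T$, each sender contributes at most one frame to each class. In a given class, let $\phi_k$ have the largest stopping time, and let $\psi_l$ be any member. By Lemma \ref{shadow}, the point $\phi_j(o)$ with $j=k-l+T_0$ is within distance $T_0+1$ of $\psi(o)\in Z$. Since $j<k$, the stopping rule forces $j<T$. So all senders of this class lie within distance $T_0+2$ of $\{\phi_j(o):0\le j<T\}$, and they occupy a volume of at most $C(L)T$. Hence the density received at $y'$ is at most $C(L)T$.

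Every receiver is $(R+1)$-bad or lies within distance $T_0+2$ of $Z$. By \eqref{mtp}, the points of the second kind have volume at most $C(L)\vol(S/\Gamma)$ in $M$. Thus \eqref{mtp} and \eqref{badvol} give
\[cN\vol(S/\Gamma)\le C(L)\,T\,\big(\En+\vol(S/\Gamma)\big).\]
The volume is finite, and for large $C_1$ the last term can be absorbed on the left.
\end{proof}

The second application identifies the ends that do not collapse.

\begin{thm}\label{puncture}
If $x_i$ diverges in $M$ and $m(x_i)$ is bounded, then a subsequence of the projections of $x_i$ converges to a puncture of $M$.
\end{thm}

\begin{proof}
Call a frame $\psi$ \emph{ascending} if the frames $\psi_{-k}$, $k\ge0$, are uniformly full, their base points diverge in $M$ with $m$ bounded, and $\omega(\psi_{-k})\to0$. By \eqref{badcpt} and Lemma \ref{reg}, the metrics $\psi_{-k}^*g$ then converge, up to scale, to the Euclidean metric. In particular $f(\psi_{-k-1})-f(\psi_{-k})\to1$.

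\medskip\noindent
\emph{Step 1: Let $\chi^i$ be pointed, uniformly full frames with $\omega(\chi^i)\le\eta$, whose base points diverge in $M$ with $m$ bounded. Along a subsequence there are $\sigma_i\in\Gamma$, integers $l_i\to\infty$ and an ascending frame $\psi$ such that $\sigma_i^{-1}\chi^i_{l_i}\to\psi$ and $\sigma_i\psi_{-l_i}$ is $C_0\eta$-close to $\chi^i$.}

Take $l_i$ from Lemma \ref{descent}(2). The points $\chi^i_{l_i}(o)$ are $R$-bad with $m$ bounded, so they project to a compact set by \eqref{badcpt}. Hence $l_i\to\infty$, and Lemma \ref{frames} provides $\sigma_i$ and $\psi$. Passing to the limit, the frames $\psi_{-k}$ are uniformly full with $m$ bounded at their base points, and
\[\omega(\psi_{-k})\le\eta,\qquad f(\psi_{-k})\ge f(\psi)+k/2 .\]
Since $f$ is bounded on uniformly full frames over a compact subset of $M$, the base points diverge in $M$. A subsequential limit of the metrics $\psi_{-k}^*g$ has a pole $P$ with $|e^{-j}P|\ge c$ for all $j$. So $P=\infty$, and $\psi$ is ascending. The closeness follows from Lemma \ref{shadow}.

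\medskip\noindent
\emph{Step 2: There is $\alpha=\alpha(n)>0$ such that, if $\psi$ is ascending and $\nu$ is a unit vector with $|\nu-o|\le\alpha$, then $\psi$ extends conformally to some half-space $\{\xi\cdot\nu>a\}$.}

Assume $\hat\psi=\mathrm{id}$, and suppose that this fails for $\nu$. For $a>0$, the Euclidean balls with center $b\nu$ and radius $b-a$ increase to $\{\xi\cdot\nu>a\}$ as $b\to\infty$. They lie in $\R^n_+$ when $b$ is near $a$. So there is a largest one to which $\psi$ extends, and it has an ideal point $p\notin\R^n_+$. From $a\le p\cdot\nu\le\alpha|p|$ and $|p|^2\le2b\,p\cdot\nu$ we get
\[a\le|p|\le2\alpha b .\]
Choose an integer $k$ with $e^k\asymp\sqrt\alpha\,b$. There is a frame $\chi$ onto this ball which has tip $p$, sends $\infty$ to the antipode of $p$, and is $C\sqrt\alpha$-close to $\psi_{-k}$. If $\alpha$ is small and $a$ is large, then $\chi$ is $\eta$-close to $\psi_{-k}$ and $\omega(\chi)\le\eta$.

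Letting $a\to\infty$, we obtain frames $\chi^j$ and integers $k_j\to\infty$. Step 1 gives $\sigma_j$, $l_j$ and an ascending frame $\psi'$. Discard finitely many $j$. By Lemma \ref{shadow},
\[\sigma_j\psi'_{-K+k_j-l_j}\ \text{ is $\beta_1$-close to }\ \psi_{-K}\quad\text{for all }K\ge k_j .\]
Fix finitely many indices $j$ and take $K$ very large. The values of $f$ on these two frames differ by at most $C$, so $k_j-l_j$ takes at most $C$ values. When $j$ and $j'$ give the same value, $\sigma_j\sigma_{j'}^{-1}$ moves $\psi_{-K}(o)$ by at most $2$. Since $m(\psi_{-K}(o))$ is bounded, the number of distinct $\sigma_j$ is bounded independently of the chosen indices.

Thus $\sigma_j$ is constant along a subsequence, and along it $\chi^j_{l_j}$ converges. This is impossible, because $\hat\chi^j(0)$ and $\hat\chi^j(\infty)$ both tend to $\infty$.

\medskip\noindent
\emph{Step 3: Conclusion.}
The ball $B_{x_i}$ has two ideal points at visual distance at least $\pi/2$. By Lemma \ref{descent}(3) and Step 1, we may assume that $x_i$ is at bounded distance from $\psi_{-l_i}(o)$, where $\psi$ is ascending, $\hat\psi=\mathrm{id}$ and $l_i\to\infty$.

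Each half-space given by Step 2, parametrized by a Euclidean motion, is again an ascending frame. The angle $\alpha$ does not depend on the frame. So the branch of $D^{-1}$ defined near infinity in the direction $o$ can be continued along every path of directions. As $\Sp^{n-1}$ is compact and simply connected, we get a lift $\Psi:\{|\xi|\ge r_0\}\to\tM$ that agrees with $\psi$ far out on the axis $\R_+o$. The spheres $\Psi\{|\xi|=r\}$ have bounded diameter, so $\Psi(\xi)$ diverges in $M$ as $|\xi|\to\infty$.

Let $N_r=\Psi\{|\xi|\ge r\}$, a closed subset of $\tM$. For large $r$ it misses $\Gamma\,\partial N_{r_0}$. If $\sigma N_r$ meets $N_r$, then $\sigma N_r\subset N_{r_0}$ by connectedness, so $\sigma$ lies in the stabilizer $G$ of this end of $\tM$. The group $G$ acts by similarities. They are isometries, since $\Psi(\xi)$ diverges in $M$. Each of them therefore moves $\Psi(\xi)$ by at most $C$ once $|\xi|$ is large, and the bound on $m$ shows that $G$ is finite. After moving its fixed point to the origin, we have the required puncture.
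\end{proof}

\section{Collapse along rotations}\label{s4}

From now on $\Gamma$ is finitely generated. By Selberg's lemma \cite{S}, $\rho(\Gamma)$ has a torsion-free subgroup of finite index. So its finite subgroups have order at most some $N_0$. We decrease $\mu$ so that $\rho(\ga)$ has infinite order for every small $\ga$. Then no element is small far out in a puncture. Theorem \ref{puncture} and Lemma \ref{small}(2) give:
\begin{equation}\label{thin}
\text{if $x_i$ diverges in $M$ and $\lambda(x_i)\le\mu$, then $\lambda(x_i)\to0$.}
\end{equation}

In this section we work with sequences and suppress the index $i$. We fix a nonprincipal ultrafilter. Limits are taken along it, and assertions are meant for almost all $i$. We use the following terms.
\begin{itemize}
\item An element $\ga$ is \emph{tiny} at $x$ if it is small at $x$ and $|X_\ga|_x\to0$.
\item A sequence $y$ is \emph{below} $x$, with constant $A$, if $\lambda(y)\to0$ and, for $\ep\le\mu/A$, every $\ep$-small element at $y$ is $A\ep$-small at $x$.
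\item A sequence $x$ is \emph{rotational} if $\lambda(x)\to0$ and, for some fixed $\ep>0$, the $\ep$-small elements at $x$ fix a common hyperbolic plane pointwise.
\end{itemize}
A sequence below a rotational sequence is rotational. Our aim is to show that rotational sequences do not exist.

\begin{lem}\label{escape}
Let $\ga$ be elliptic and tiny at $y$, with fixed set $F$, and let $d(\Phi(y),F)\ge1$. Then there is a sequence $z$ below $y$, with constant $C(n)$, at which no tiny element has fixed set $F$.
\end{lem}

\begin{proof}
Take the path $c$ of Lemma \ref{mono}(2) from $y$, and put $\mu_0=\mu/C$. Consider the elliptic elements with fixed set $F$ that are $\mu_0$-small somewhere on $c$. They are small at $y$, so for each $i$ they are finite in number. Their norms tend to infinity along $c$. Let $z=c(t)$ be the last point at which one of them, say $\ga'$, is $\mu_0$-small.

Since $\ga$ is tiny at $y$, we have $t\to\infty$, and hence $d(\Phi(z),F)\to\infty$. Only finitely many elements are small over a compact set, so $z$ diverges in $M$. By \eqref{thin}, $\lambda(z)\to0$. The field of any element small at $z$ commutes with $X_{\ga'}$, and so preserves $F$. By Lemma \ref{mono}(2), $z$ is below $y$. The last assertion follows from the choice of $z$.
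\end{proof}

A \emph{simple rotation} is an elliptic element whose fixed set $F$ has codimension two. For such an element $|X_\ga|_z^2$ is a constant multiple of $\cosh 2d(z,F)$.

\begin{lem}\label{exist}
Let $x$ be rotational. There is a sequence $y$ below $x$ such that every tiny element at $y$ is a simple rotation whose fixed set $F$ satisfies
\[d(\Phi(\cdot),F)<1\ \text{ on }B(y,100),\qquad d(\Phi(x),F)\le C_2=C_2(n).\]
\end{lem}

\begin{proof}
Start with $y=x$. Suppose that some tiny element at $y$ has a fixed set $F$ with $d(\Phi(y'),F)\ge1$ for some $y'\in B(y,100)$. Apply Lemma \ref{escape} at $y'$, and replace $y$ by the resulting sequence. This removes $F$ from the list of fixed sets of tiny elements, and adds nothing to it. After at most $2^n$ steps we reach a sequence $y$, below $x$ with constant $C(n)$, for which the first inequality holds.

Let $\ga$ be tiny at $y$, and let $k=\dim F\geq2$. Let $\Sigma\cong\Sp^{n-k}$ be the fiber of $\pi_F$ through $Dy$. By \eqref{prod} and the completeness of $\kappa$, all paths in $\Sigma$ from $Dy$ of $h_F$-length at most $30$ lift to $\tM$. If $n-k\ge2$, then $\Sigma$ is a union of two caps with connected intersection, so it lifts to a compact sphere through $y$. The field $X_\ga$ is tangent to $\Sigma$, so $\ga$ preserves the lifted sphere. Then $\ga$ has finite order, contrary to the choice of $\mu$.

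Hence $k=n-1$. The second inequality now follows from $|X_\ga|_x\le C(n)|X_\ga|_y$.
\end{proof}

The next lemma is the place where the volume bound is used.

\begin{lem}\label{unique}
Let $x$ be rotational. Let $\ga_1,\ga_2$ be simple rotations, tiny at $x$, whose fixed sets $F_1,F_2$ are at bounded distance from $\Phi(x)$. Then $F_1=F_2$.
\end{lem}

\begin{proof}
Suppose not. The two rotations commute, so they rotate orthogonal planes and $\dim F_1\cap F_2=n-3$. As $x$ is rotational, $n\ge5$. In this proof constants may depend on the sequence, but not on $i$. Put $\lambda=\lambda(x)$. Let $\ga_0$ realize $\lambda$, with field $X_0$ and fixed set $F_0$.

Let $\ep$ be as in the definition of a rotational sequence. The fields of the $\ep/2$-small elements at $x$ are $\lambda$-separated, and they lie in a space of dimension at most $(n-1)/2$. Sorting frames into classes as in Lemma \ref{small}(2), we get
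\begin{equation}\label{mbound}
m(x)\le C\lambda^{-(n-1)/2}.
\end{equation}

\noindent
\emph{Step 1: A half-ball that lifts almost down to an axis.}
Choose coordinates in which all $\ep$-small elements at $x$ fix $\infty$ and $\Phi(x)=(0,1)$. Let $A_1,\dots,A_q\subset\R^n$, $q\le n$, be the Euclidean axes of the simple rotations among them, with $A_1,A_2$ those of $\ga_1,\ga_2$. The affine field $X_0/\lambda$ has a nonzero limit, and the limits of $A_1$ and $A_2$ together span $\R^n$. So the limit field is not identically zero on one of them, say the first. After a similarity from a fixed compact set, we may assume that
\[A_1=\R^{n-2}\times\{0\},\qquad |X_0|\asymp\lambda\ \text{ on }\{|\xi|\le10\},\]
and that $A_2,\dots,A_q$ miss this ball. Since $|\nabla X_0|\le C\lambda$, the ball is at distance at least $c$ from $\partial F_0$. Consequently:
\begin{itemize}
\item[$(*)$] for $|\xi|\le10$ and $h\le10$, the vertical segment from $(\xi,h)$ to $(\xi,1)$ is within bounded distance of the perpendicular from $(\xi,h)$ to $F_0$.
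\end{itemize}
Write $r(\xi)=\dist(\xi,\bigcup_jA_j)$. By Lemma \ref{exist} and \eqref{euc}, every sequence $y$ below $x$ satisfies
\begin{equation}\label{ratio}
r(Dy)\le C_3\,\de(y),\qquad C_3=C_3(n).
\end{equation}

Let $W=\{|\xi|<9,\ \xi_n>\lambda^{7/8}\}$. Join $Dx$ to $o$ by a path of bounded length on which $r\ge c$, and continue along a straight segment to an arbitrary point of $W$. Lift this path from $x$ for as long as $r\le2C_3\de$, and let $y$ be any point reached. We claim that $y$ is below $x$.

The first part of the lift has bounded length, so assume that $y$ is on the second. By \eqref{euc}, $\ga_0$ and $\ga_1$ are tiny along the lift. Then \eqref{free} gives $\de\le\dist(\cdot,A_1)$, so $\de\asymp\dist(\cdot,A_1)$ on the segment. Thus the $\Phi$-image of the lifted path is within bounded distance of the vertical segment from $(Dy,\de(y))$ to $(Dy,1)$. The field of an element small at $y$ commutes with $X_0$, so it preserves $F_0$. The claim follows from $(*)$, Lemma \ref{mono}(1) and Lemma \ref{small}(1).

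By \eqref{ratio}, the equality $r=2C_3\de$ is never reached. So the convex set $W$ lifts to $\tM$, with $o$ at bounded distance from $x$. We identify $W$ with its lift.

\medskip\noindent
\emph{Step 2: Branching points.}
Let $h=\lambda^{3/4}$, and put $z_a=(a,0,h)$ for $a\in\R^{n-2}$ with $|a|\le2$. Then $h-\lambda^{7/8}\le\de(z_a)\le h$. The Euclidean ball of radius $\de(z_a)$ about $z_a$ has an ideal point. This point is outside $W$, so it is within $o(h)$ of $(a,0,0)$.

Fix $a$ with $|a|\le1$. The balls about the points $z_{a'}$ with $|a'-a|\le h/2$ give pointed $L$-full frames based at $z_a$. Their tips approximate, to within $o(1)$ in the visual metric, every point of a segment of visual length comparable to $1$. So, after enlarging $L$, for each fixed small $s$ all these $z_a$ are $(L,s,\lfloor c/s\rfloor)$-branching. Fix $s$ so small that Proposition \ref{volume} applies.

Let $\mathcal A$ be the union of the Euclidean balls of radius $ch$ about the points $z_a$, where $a$ runs over a maximal $h$-separated subset of $\{|a|\le1\}$. Then
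\begin{equation}\label{Avol}
\vol(\mathcal A)\ge ch^{-(n-2)},\qquad \vol(\Gamma\mathcal A/\Gamma)\le C\En .
\end{equation}

\noindent
\emph{Step 3: The projection $\mathcal A\to M$ has multiplicity at most $Cm(x)$.}
Fix $y\in\mathcal A$, and let $\sigma y\in\mathcal A$. The Euclidean unit ball $B^\sigma$ about $x^\sigma=\sigma y+(1-h/2)o$ lies in $W$ and contains $\sigma y$. Its center is at bounded distance from $x$.

By $(*)$, the point $\Phi(\sigma^{-1}x^\sigma)$ is within bounded distance of the point reached from $\Phi(y)$ by traveling a distance $\log(1/h)$ in the direction of $\sigma^{-1}F_0$. There are at most $2^n$ possibilities for $\sigma^{-1}F_0$, since it is the fixed set of the element $\sigma^{-1}\ga_0\sigma$, which is small at $y$. So the points $\Phi(\sigma^{-1}x^\sigma)$ lie in boundedly many balls of bounded radius.

Choose frames onto $\sigma^{-1}B^\sigma$ based at $\sigma^{-1}x^\sigma$. They are uniformly full, and their images all contain $y$. By the first assertion of Lemma \ref{frames}(1), they fall into boundedly many classes of $\eta$-close frames. Hence the points $\sigma^{-1}x$ lie in boundedly many balls of bounded radius in $\tM$, and \eqref{mult} gives the claim.

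\medskip
Combining Step 3 with \eqref{mbound} and \eqref{Avol}, we obtain
\[\En\ge c\,\lambda^{\frac{n-1}2-\frac{3(n-2)}4}=c\,\lambda^{-\frac{n-4}4}\to\infty,\]
which contradicts \eqref{energy}.
\end{proof}

\begin{thm}\label{norot}
There is no rotational sequence.
\end{thm}

\begin{proof}
Suppose there is one, and take $y$ from Lemma \ref{exist}. By Lemma \ref{unique}, all tiny elements at $y$ have the same fixed set $F$, of dimension $n-1$. Let $\ga$ be one of them. Put $b=C_2+2$, and let $U$ be the component of $\{d(\Phi(\cdot),F)<b\}$ containing $y$. By Lemma \ref{small}(1), $\ga$ is uniformly tiny on $\overline U$.

\medskip\noindent
\emph{Step 1: The group $H=\{\sigma\in\Gamma:\sigma F=F,\ \sigma U=U\}$ preserves a point or geodesic $\cc\subset F$, or a point $\cc\in\partial F$.}

Every point of $\partial U$ is $\mu/10$-elementary. Otherwise there is a rotational sequence $z\in\partial U$. Lemma \ref{exist} then gives a simple rotation, tiny at $z$, whose fixed set is within distance $C_2$ of $\Phi(z)$. Since $d(\Phi(z),F)=b$, this contradicts Lemma \ref{unique}.

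As $\Gamma$ is finitely generated, some compact set $K\subset M$ has connected preimage $\widetilde K$. The function $\lambda$ is bounded below on $\widetilde K$, so $\widetilde K$ misses $\overline U$. Let $O$ be the component of $\tM\setminus\overline U$ containing $\widetilde K$. It is $H$-invariant. The closed sets $\overline O$ and $\tM\setminus O$ are connected and cover $\tM$. A simply connected manifold is unicoherent, so their intersection $\partial O\subset\partial U$ is connected.

The center is therefore constant on $\partial O$, and its value $\cc$ is $H$-invariant. It lies in $F\cup\partial F$, because $\ga$ is tiny on $\partial O$.

\medskip\noindent
\emph{Step 2: A flow away from $\cc$.}
Consider the gradient flow of $b_\cc$ on $F\setminus\cc$, extended trivially to $(F\setminus\cc)\times\Sp^1\subset\Sp^n$. It commutes with $H$. It strictly increases $h_F$-volume, since $\dim F\ge2$. Lift it to $\tM$, and start it from the nonempty open set $\Omega_0=\{y'\in B(y,1):\pi_FDy'\notin\cc\}$. By \eqref{prod}, a lifted trajectory continues as long as $d(\Phi,F)\le1$.

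Let $z$ be a point reached in this way, and let $\ga'$ be small at $z$. Then $\ga'$ commutes with $\ga$ and $\ga'z\in B(z,1)\subset U$. So $\ga'\in H$, and $X_{\ga'}$ preserves $\cc$. By \eqref{prod}, Lemma \ref{mono}(1) and Lemma \ref{small}(1), $z$ is below $y$ with constant $C(n)$. In particular, all tiny elements at $z$, and at any sequence below $z$, have fixed set $F$. Lemma \ref{escape} now excludes $d(\Phi(z),F)=1$.

Thus all trajectories from $\Omega_0$ exist for all positive time and stay in $\{d(\Phi,F)<1\}$. Let $\Omega\subset U$ be their union. If $z$ and $\sigma z$ both lie in $\Omega$, then $\sigma\ga\sigma^{-1}$ is tiny at $\sigma z$. So $\sigma F=F$, and hence $\sigma\in H$.

Now fix an index $i$ for which these conclusions hold. Then $H\Omega/H$ embeds in $M$. On it $\lambda$ lies between $c\lambda(y)$ and $\mu$, so it is relatively compact by \eqref{thin}. By \eqref{prod} it has finite positive $h_F$-volume. The time one map sends it injectively into itself and strictly increases this volume, which is impossible.
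\end{proof}

\section{Proof of main theorems}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
The holonomy is injective on the finite group of a puncture, so $m\le N_0$ far out in every puncture. There are only finitely many punctures. Otherwise we could choose disjoint neighborhoods of all of them, and a point far out in each, in contradiction with Theorem \ref{puncture}. Outside neighborhoods of the punctures, $\lambda\to0$ at infinity, by Theorem \ref{puncture} and Lemma \ref{small}(2).

Fix $\ep\ll\mu_1\ll\mu$, with ratios depending only on $n$. By Theorem \ref{norot}, there is a smooth compact domain whose complement consists of neighborhoods of the punctures and finitely many unbounded components on whose closures every point is $\ep$-elementary. Let $E$ be one of these closures, $\tE$ a component of its preimage, and $\Gamma_E$ the stabilizer of $\tE$. The center $\cc$ is constant on $\tE$. It is preserved by $\Gamma_E$, and by the fields of all elements small at points of $\tE$.

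\medskip\noindent
\emph{Step 1: If $b_\cc$ is $\Gamma_E$-invariant, then $b_\cc\circ\Phi$ is bounded above on $\tE$.}

This function descends to $E$. Suppose that its value at $x$ exceeds $1+\max_{\partial E}b_\cc\circ\Phi$. The path of Lemma \ref{mono}(2) from $x$ stays in $\tE$, and $\lambda\ge c\lambda(x)$ along it. So it projects to a compact subset of $E$. But $b_\cc\circ\Phi$ tends to infinity along it, a contradiction.

\medskip\noindent
\emph{Step 2: The center lies in $\Sp^n$.}

Otherwise $b_\cc$ is invariant, and by Step 1 the set $\Phi(\tE)$ is within bounded distance of $\cc$. A field preserving a point or a geodesic has constant norm along it. By Lemma \ref{small}(1), an element of sufficiently small norm at one point of $\tE$ is then small on all of $\tE$, with comparable norm. This is incompatible with $\lambda\to0$ at infinity.

We may thus take $\cc=\infty$. Then \eqref{euc} holds on $\tE$, the group $\Gamma_E$ acts by similarities, and every point of $\tE$ has an $\ep$-small parabolic element.

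\medskip\noindent
\emph{Step 3: After enlarging the compact domain, $\Gamma_E$ acts by Euclidean isometries.}

If $\ga$ is parabolic and small at a point of $\tE$, then $X_\ga$ is a Euclidean Killing field. Put
\[\tau(\ga)=\min_{\R^n}|X_\ga|>0,\qquad\theta(\ga)=|\nabla X_\ga| .\]
Conjugation by a similarity of ratio $a$ multiplies $\tau$ by $a$ and preserves $\theta$. By \eqref{euc}, $\theta(\ga)\le C_4\ep$ whenever $\ga$ is $\ep$-small. Define
\[\tau(x)=\min\{\tau(\ga):\ga\text{ parabolic and $\mu_1$-small at }x,\ \theta(\ga)\le C_4\ep\}.\]
We claim that outside a compact subset of $E$ every minimizer is $\mu_1/3$-small at $x$. Such a minimizer is a competitor at all points within distance $1$, so the claim makes $\tau$ locally constant there. As $\tau$ is equivariant, this proves Step 3.

To prove the claim, let $x_i\in\tE$ diverge in $M$, and let $\ga_i$ be minimizers. Follow the Euclidean segment from $x_i$ toward an ideal point of the ball of radius $\de(x_i)$ about it. Along this segment $\de$ decreases to $0$ at unit speed. So if $y$ comes after $y'$ on it, every similarity field satisfies
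\[\frac{|X(Dy')|}{\de(y')}\le\frac{|X(Dy)|}{\de(y)}+|\nabla X| .\]
Hence, while the segment stays in $\tE$, the $\ep$-small parabolic elements along it are $C\ep$-small at $x_i$. There are finitely many of these, and the norm of each tends to infinity as $\de\to0$. So the segment must reach $\partial\tE$, first at a point $y_i$, and $\tau(\ga_i)\le C\de(y_i)$.

After applying elements of $\Gamma_E$ and passing to a subsequence, $y_i\to y$, and the unit vectors from $Dy_i$ toward $Dx_i$ converge to some $\nu$. The segments have $\kappa$-length tending to infinity, so $\de(x_i)\to\infty$. The Euclidean balls of radius $\de(x_i)$ about $x_i$ therefore converge to a half-space of $\tM$ that contains $y$ and has inner normal $\nu$. For large $i$ it contains the segment from $y_i$ to $x_i$, and $x_i$ is at Euclidean distance at least $\de(x_i)/2$ from its boundary.

Within this half-space, move straight from $x_i$ to $y+\de(x_i)\nu$, and then out along the ray $y+t\nu$. By \eqref{euc}, $\ga_i$ remains $C\mu_1$-small along this path. So any two of the $\ga_i$ are small at a common point, and they commute.

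Commuting Euclidean Killing fields attain their minimal lengths at a common point $q$, since the minimum set of each is an affine subspace preserved by the others. The numbers $\tau(\ga_i)$ are bounded, and $|Dx_i-q|\le\de(x_i)+O(1)$. Thus
\[|X_{\ga_i}|_{x_i}\le C\Big(\frac{\tau(\ga_i)+\theta(\ga_i)|Dx_i-q|}{\de(x_i)}+\theta(\ga_i)\Big)\le C\ep+o(1)<\mu_1/3\]
for large $i$. This proves the claim.

\medskip\noindent
\emph{Step 4: Conclusion.}

The flat metric $D^*|d\xi|^2$ now descends to $E$, and $b_\infty=-\log h$ is $\Gamma_E$-invariant. By Step 1 and \eqref{euc}, $\de$ is bounded below on $\tE$. So the flat metric dominates a positive multiple of $\kappa$, and it is complete on $E$. Each puncture carries the complete flat metric of $\{|\xi|\ge1\}/G$. Joining these finitely many conformal metrics to $g$ by a partition of unity gives the required metric.

Finite topological type follows from \cite{Ab}. The small parabolic elements found in Step 2 are represented by short loops arbitrarily far out in $E$, which gives the last assertion.
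\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
An end with trivial holonomy is a puncture with $G=1$, and it can be filled in conformally by one point. Conversely, removing a point from a manifold of dimension at least three leaves a simply connected end. If $M$ is simply connected, all its ends have trivial holonomy. The compactification is then closed, simply connected and locally conformally flat, so it is $\Sp^n$ by Kuiper's theorem \cite{Ku}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $n=2k+1$, and write the points of $\Sp^n$ as $(z_1,z_2,z_3)\in\mathbb C\times\mathbb C\times\mathbb C^{k-1}$. On $\{|z_1|<1\}$ the metric $g_{\Sp^n}/(1-|z_1|^2)$ is the product $\Hy^2\times\Sp^{2k-1}$. Here $z_1$ is the Klein coordinate of $\Hy^2$, so $|z_1|=\tanh r$ at distance $r$ from the origin. The same holds for $z_2$. The collars
\[V_j=\{\tanh1<|z_j|<\tanh2\},\qquad j=1,2,\]
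are disjoint subsets of $Y=\{|z_1|,|z_2|<\tanh2\}$. Fix a conformal metric on $\overline Y$, with conformal factor depending only on $|z_1|$ and $|z_2|$, which equals $g_{\Sp^n}/(1-|z_j|^2)$ on $V_j$.

For distinct primes $p,q$, put $\zeta_p=e^{2\pi\sqrt{-1}/p}$. Let $G_{pq}$ be generated by the diagonal maps $(1,\zeta_p,\zeta_p)$ and $(\zeta_q,1,\zeta_q)$. It acts isometrically on $Y$. The action is free, because at each point either $z_3\ne0$ or $z_1z_2\ne0$.

Label the vertices $v$ of the infinite trivalent tree by distinct large primes $p_v$ with $\sum1/p_v<\infty$. Suppose that $v$ has label $p$ and its neighbors have labels $q_1,q_2,q_3$. Let $\Hy^2/\Lambda_v$ be a hyperbolic projective plane with cone points of orders $q_1,q_2,q_3$, so that
\[\Lambda_v=\langle a,c_1,c_2,c_3\mid c_j^{q_j}=1,\ a^2c_1c_2c_3=1\rangle .\]
Its area is less than $4\pi$. When the primes are large, the Margulis lemma shows that the discs of radius $2$ about the cone points are embedded and disjoint.

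Define $\Lambda_v\to U(k)$ by sending $c_j$ to $\operatorname{diag}(1,\zeta_{q_j},\dots,\zeta_{q_j})$, and $a$ to a diagonal matrix satisfying the last relation. Let $\mathbb Z_p$ act on $\Sp^{2k-1}$ by scalars. From
\[\big(\Hy^2\times\Sp^{2k-1}/\mathbb Z_p\big)/\Lambda_v\]
remove the parts lying over the closed unit discs about the three cone points. What remains is a locally conformally flat manifold $P_v$ of volume at most $C/p$. Its part over the annulus $1<r<2$ about the cone point of order $q_j$ is isometric to $V_1/G_{pq_j}$.

For each edge $vw$, glue $Y/G_{p_vp_w}$ to $P_v$ along the first collar and, symmetrically, to $P_w$ along the second. The resulting manifold is locally isometric to $Y$ or to $\Hy^2\times\Sp^{2k-1}$. So it is locally conformally flat with bounded curvature, and its volume is at most $C\sum1/p_v$.

The pieces are connected and relatively compact, and crossing a collar takes length at least $1$. Hence the metric is complete, and the ends of the manifold are the ends of the tree.
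\end{proof}

\end{document}
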